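# Gaussian optimizers for arbitrary bosonic Gaussian channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two general forms of the quantum Gaussian optimizer conjecture. First, Gaussian inputs determine the Schatten $p\to q$ norm of every multimode Gaussian channel, and this norm is multiplicative. Second, among independent finite-energy inputs with prescribed entropies, Gaussian states minimize every positive combination of output entropies of Gaussian channels. No phase symmetry is assumed. Both problems therefore reduce to optimizations over Williamson's symplectic eigenvalues. Consequences include the constrained minimum output entropy conjecture for all Gaussian channels and the entropy photon-number inequality for amplifiers.

## 1. Introduction

A bosonic system with finitely many modes has quadratures $R_a$ with $[R_a,R_b]=i\Omega_{ab}$, Weyl operators $W(x)=e^{ix\cdot R}$, and total photon number $\hat N$. Write $\chi_Z(x)=\operatorname{Tr}ZW(x)$. A state has *finite energy* if $\operatorname{Tr}\rho\hat N<\infty$. We then put $V(\rho)_{ab}=\operatorname{Re}\operatorname{Tr}\rho R_aR_b$.

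Gaussian states are the displacements of the states $\gamma_V$ with characteristic function $e^{-x^TVx/2}$. Up to an irrelevant displacement, a Gaussian channel is a quantum channel of the form
$$\chi_{\Phi(Z)}(x)=\chi_Z(K^Tx)\,e^{-x^T\Gamma x/2}.$$
It maps $\gamma_V$ to $\gamma_{KVK^T+\Gamma}$.

Let $g(t)=(t+1)\log(t+1)-t\log t$. If $V$ has symplectic eigenvalues $\nu_j\ge\frac12$, Williamson's theorem gives
$$S(\gamma_V)=\sum_jg(\nu_j-\tfrac12),\qquad \|\gamma_V\|_p=\prod_j\big[(\nu_j+\tfrac12)^p-(\nu_j-\tfrac12)^p\big]^{-1/p}.$$

Idel, Soto Gaona and Wolf [1] developed the perturbation theory of Williamson's normal form and applied it to Gaussian entropies and the Gaussian entanglement of formation. Such formulas solve the underlying optimization problems only if non-Gaussian states can do no better. Classically, this is guaranteed by Lieb's theorem that Gaussian kernels have only Gaussian maximizers [2], and by its entropic relatives [3]. The quantum counterparts are the Gaussian optimizer conjectures, reviewed in [4].

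### Results

Let $\|\Phi\|_{p\to q}=\sup\|\Phi(X)\|_q/\|X\|_p\in(0,\infty]$, where $X\ne0$ ranges over trace-class operators.

**Theorem 1.** *For all Gaussian channels and all $1\le p\le q\le\infty$,*
$$\|\Phi\|_{p\to q}=\sup_V\frac{\|\gamma_{KVK^T+\Gamma}\|_q}{\|\gamma_V\|_p},\qquad \|\Phi_1\otimes\Phi_2\|_{p\to q}=\|\Phi_1\|_{p\to q}\|\Phi_2\|_{p\to q}.$$

Next, take finitely many bosonic systems $A_i$ and finitely many Gaussian channels $\Phi_\ell$ defined on their joint system. Fix numbers $c_\ell>0$ and real positive semidefinite matrices $\Lambda_i$. For a tuple $\rho=(\rho_i)$ of finite-energy states, put
$$\mathcal C(\rho)=\sum_\ell c_\ell\,S\Big(\Phi_\ell\big(\textstyle\bigotimes_i\rho_i\big)\Big)+\sum_i\operatorname{tr}\Lambda_iV(\rho_i).$$

**Theorem 2.** *Fix numbers $s_i\ge0$.*

*(a) The infimum of $\mathcal C$ subject to $S(\rho_i)=s_i$ is unchanged if all $\rho_i$ are required to be Gaussian.*

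*(b) Suppose each $A_i$ consists of $n$ copies of a system, $\Phi_\ell=\Theta_\ell^{\otimes n}$, and each $\Lambda_i$ is a direct sum of $n$ equal blocks. Then one may further require $\rho_i=\gamma_i^{\otimes n}$ with $\gamma_i$ Gaussian.*

In particular, Gaussian states give the best constant in every inequality of Brascamp–Lieb type,
$$\sum_id_iS(\rho_i)\le\sum_\ell c_\ell S\big(\Phi_\ell(\textstyle\bigotimes_i\rho_i)\big)+\text{const}.$$
The case of one input and one channel is the constrained minimum output entropy conjecture, for an arbitrary Gaussian channel.

**Corollary 3.** *Let $\Theta$ be a Gaussian channel from several modes to one mode. Let $\Gamma$ be its noise matrix, and write $K=(K_1,K_2,\dots)$ in $2\times2$ blocks. For an $n$-mode state put $\mathsf N(\rho)=g^{-1}(S(\rho)/n)$. Then all finite-energy $n$-mode states $\rho_i$ satisfy*
$$\mathsf N\big(\Theta^{\otimes n}(\textstyle\bigotimes_i\rho_i)\big)+\tfrac12\ \ge\ \sum_i|\det K_i|\,\big(\mathsf N(\rho_i)+\tfrac12\big)+\sqrt{\det\Gamma}.$$

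*Proof.* Theorem 2(b) reduces the claim to $n=1$ and Gaussian inputs. There $\mathsf N+\frac12=\sqrt{\det V}$, and $\sqrt{\det}$ is superadditive on positive semidefinite $2\times2$ matrices. ∎

For a two-mode squeezer of gain $\kappa\ge1$ this is the amplifier entropy photon-number inequality conjectured in [5]:
$$\mathsf N(\rho_{\rm out})\ge\kappa\,\mathsf N(\rho_1)+(\kappa-1)\big(\mathsf N(\rho_2)+1\big).$$

### Previous results

**Norms.** The case $p=1$ was proved for gauge-covariant channels by Giovannetti, Holevo and García-Patrón [6], and for all Gaussian channels by Gao and Adesso [7]. The case $p=q$ was treated by Frank and Lieb and by Holevo [8]. For $1<p<q$, De Palma, Trevisan and Giovannetti [9] handled the one-mode quantum-limited attenuator and amplifier, and conjectured the multimode phase-covariant case. A sharp Young inequality for the beam splitter appears in [10].

**Entropies.** The constrained minimum was known for one-mode phase-covariant channels [11] and for multimode entanglement-breaking attenuators and amplifiers [12]. OpenAI [13] proved the beam-splitter case of Corollary 3, which covers tensor powers of thermal attenuators. Beigi and Mehrabi [14] independently treated additive noise and a range of attenuators, and they point out that amplifiers are not covered by these results.

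For pure inputs, Adesso [15] and Gao and Adesso [16] proved Gaussian optimality for the entanglement of formation, and [16] also treats the classical capacity. Bosonic Brascamp–Lieb inequalities for noiseless linear maps appear in [17].

To my knowledge, Theorem 1 for general channels with $1<p<q$, Theorem 2 beyond these special cases, and the multimode amplifier inequality are new. We make no claim about quantum side information or about negative coefficients $c_\ell$.

### Method

We take two optimizers of a regularized problem and mix them on a beam splitter, following Lieb's doubling argument [2]. This gives a null direction of the two-copy Hessian. We then show that the one-copy second-order conditions force this direction to be zero. Hence the two optimizers are Gaussian and have the same covariance. Tensorization of second-order conditions goes back to Gour and Friedland [18].

We owe several ideas to [13]: the calculus of weights in §2, the logarithmic ($\alpha=1$) case of the interpolation result together with its auxiliary quadratic minimization, and its combination with variance, Hessian and relaxation estimates in §5.

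There are two main new ingredients. One is an interpolation theorem for all Schatten exponents, monotone in the exponent. The other is the comparison of an optimizer with a second optimizer instead of a prescribed thermal state, which removes the need for phase symmetry.

## 2. Interpolation of weights

Let $T$ be a linear map from finitely supported functions on a countable set $I_{\rm in}$ to functions on a countable set $I_{\rm out}$. A *weight* is a positive function $w$ on $I_{\rm in}\sqcup I_{\rm out}$. Write $w[\xi]=\sum w|\xi|^2$, summed over the domain of $\xi$. Call $w$ **admissible** if
$$w[T\xi]\le w[\xi]\qquad\text{for all finitely supported }\xi.$$

Positive linear combinations of admissible weights are admissible. So are pointwise limits, by Fatou's lemma. If $w$ is admissible for $T$ and $w'$ for $T'$, then $w\otimes w'$ is admissible for $T\otimes T'$, as one sees by applying one factor at a time.

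In our applications the indices label matrix entries and $T$ is bounded on the trace class. Truncation and Fatou's lemma then extend admissibility to all trace-class $\xi$.

For $P,Q>0$ and $l\ge0$ define
$$B_l(P,Q)=\frac{P+Q}2-\frac{(P-Q)^2}{2(P+Q+2l)}.$$
This is strictly increasing in $l$ unless $P=Q$. It satisfies
$$B_l(P,Q)|x|^2=\min_{y\in\mathbb C}\Big\{\tfrac12P|x+y|^2+\tfrac12Q|x-y|^2+l|y|^2\Big\}.\tag{1}$$
The unique minimizer is $y=\frac{Q-P}{P+Q+2l}x$, and at that point
$$P(x+y)=B_lx-ly,\qquad Q(x-y)=B_lx+ly.\tag{2}$$

Suppose $P,Q$ are admissible and $l$ is admissible or zero. Then $B_l(P,Q)$ is admissible: take the pointwise minimizer $y$ on the input and use $Ty$ as a competitor on the output. In particular the parallel sum $P:Q=PQ/(P+Q)=B_0(P,Q)/2$ is admissible.

For $h\in(0,\infty)^4$ and $0<\alpha\le1$ define
$$L_\alpha(h)=\frac{\int_0^\infty r^{1+\alpha}\prod_i(r+h_i)^{-1}\,dr}{\int_0^\infty r^{\alpha}\prod_i(r+h_i)^{-1}\,dr}.$$

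**Lemma 4.** *$L_\alpha(h)$ is strictly increasing in $\alpha$. If $h_1,\dots,h_4$ are admissible weights, then so is $L_\alpha(h)$.*

*Proof.* For $b\in\{1,2,\dots\}^4$ put $|b|=\sum b_i$. Let $\mathbb E_b$ denote expectation for the density proportional to $r^\alpha\prod(r+h_i)^{-b_i}$, and put $l_b=\mathbb E_br$. Then $L_\alpha=l_{(1,1,1,1)}$, and $\partial_\alpha L_\alpha=\operatorname{Cov}(r,\log r)>0$.

From the definitions,
$$\mathbb E_b\frac r{r+h_i}=\frac{l_{b+e_i}}{h_i+l_{b+e_i}}.$$
Integrating the derivatives of $r^{\alpha+1}\prod(r+h_i)^{-b_i}$ and $r^{\alpha+2}\prod(r+h_i)^{-b_i}$ over $(0,\infty)$ gives
$$\sum_ib_i\,\mathbb E_b\frac r{r+h_i}=\alpha+1,\qquad l_b=\frac{\sum_ib_i\,(h_i:l_{b+e_i})}{|b|-\alpha-2}.\tag{3}$$

The weight $m_b=(\alpha+1)/\sum_i(b_i/h_i)$ is admissible. The first identity in (3) yields
$$l_b-\frac{\mathbb E_br^2}{\min_i h_i}\le m_b\le l_b.$$
The law defining $\mathbb E_b$ is stochastically dominated by the law with density proportional to $r^\alpha(r+\max h_i)^{-|b|}$, because the ratio of the densities is nonincreasing. For fixed $h$ we therefore have $\mathbb E_br^2=O(|b|^{-2})$, while $m_b\ge\min h_i/|b|$. Hence
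$$\lambda_N:=\min_{|b|=N}m_b/l_b\longrightarrow1.$$

Start the recursion in (3) at level $|b|=N$ with $m_b$ in place of $l_b$, and run it down to $b=(1,1,1,1)$. The result $L^{(N)}$ is admissible. The map $t\mapsto h:t$ is increasing, and $h:(\lambda t)\ge\lambda(h:t)$ for $\lambda\le1$. By induction, $\lambda_NL_\alpha\le L^{(N)}\le L_\alpha$. Thus $L^{(N)}\to L_\alpha$ pointwise. ∎

Define, with their continuous values at $z=0$,
$$\varphi_\alpha(z)=\frac{\sinh(1-\alpha)z}{\sinh\alpha z}\quad(0<\alpha<1),\qquad\varphi_1(z)=\frac z{\sinh z}.$$

**Lemma 5 (addition formula).** *For real $z,z'$ let*
$$h=\big(e^z\varphi_\alpha(z'),\ e^{-z}\varphi_\alpha(z'),\ \varphi_\alpha(z)e^{z'},\ \varphi_\alpha(z)e^{-z'}\big).$$
*Put $M=\varphi_\alpha(z)\varphi_\alpha(z')$ if $\alpha<1$, and $M=0$ if $\alpha=1$. Then*
$$\varphi_\alpha(z+z')=B_{L_\alpha(h)}(P,Q),\qquad P=B_M(h_2,h_3),\quad Q=B_M(h_1,h_4).\tag{4}$$
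*For $\alpha<1$, we have $P=Q$ if and only if $z=z'$.*

*Proof.* Both $B$ and $L_\alpha$ are homogeneous of degree one. So the case $\alpha=1$ follows on dividing (4) by $1-\alpha$ and letting $\alpha\uparrow1$.

Let $\alpha<1$. In proving (4) we may assume by continuity that $z,z',z\pm z'\ne0$. Put $t_i=h_i/M$ and $L=L_\alpha(t)$. The $t_i$ are distinct, because
$$\frac{e^z}{\varphi_\alpha(z)}=\frac{\int_0^\alpha e^{2rz}dr}{\int_0^{1-\alpha}e^{-2rz}dr}$$
is strictly increasing in $z$. With $x=\alpha z$ and $y=(1-\alpha)z$,
$$1+t_1=e^{x}\frac{\sinh z}{\sinh y},\qquad1+t_2=e^{-x}\frac{\sinh z}{\sinh y}.\tag{5}$$
Thus $t^\alpha/(1+t)$ has a common value $k$ at $t_1,t_2$, and likewise a common value $k'$ at $t_3,t_4$. This function takes each value at most twice, so $k\ne k'$.

Put
$$\psi_0=(t+1)(t+L),\qquad\psi_1=(t-t_1)(t-t_2),\qquad\psi_2=(t-t_3)(t-t_4).$$
By definition, $\int_0^\infty r^\alpha(r-L)\prod(r+t_i)^{-1}dr=0$. Evaluating by residues gives
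$$\sum_i\frac{t_i^\alpha(t_i+L)}{(\psi_1\psi_2)'(t_i)}=0.$$
This reads $kA+k'A'=0$, where $A$ and $A'$ are the sums of the residues of $\psi_0/(\psi_1\psi_2)$ at $t_1,t_2$ and at $t_3,t_4$. By degree, $A+A'=0$. Hence $A=0$, which says that $\psi_0/\psi_2$ takes equal values at $t_1$ and $t_2$. Therefore $\psi_0$ is a linear combination of $\psi_1$ and $\psi_2$.

Next note that
$$\frac2{B_l(P,Q)+l}=\frac1{P+l}+\frac1{Q+l}.$$
So $B_l(P,Q)$ is the harmonic conjugate of $-l$ with respect to $P,Q$. This relation is invariant under Möbius maps, and we check it in the coordinate $s=1/(1+t)$.

By (5), $t_1$ and $t_2$ map to $c-d$ and $c+d$, where
$$d=\frac1{\coth x+\coth y},\qquad c=d\coth x.$$
Define $x',y',c',d'$ in the same way from $z'$, and put $\bar c=(c+c')/2$. Then $P/M$ and $Q/M$ map to $\bar c\pm(d-d')/2$. By continuity this holds for all $z,z'$. Since $d$ is odd and strictly increasing in $z$, the last assertion of the lemma follows.

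The function $\psi_0/(1+t)^2=1+(L-1)s$ is a combination of $(s-c)^2-d^2$ and $(s-c')^2-d'^2$. It has no quadratic term, so it is a multiple of their difference. Hence $-L$ maps to
$$e=\bar c-\frac{d^2-d'^2}{2(c-c')}.$$
Finally, $\varphi_\alpha(z+z')/M=(\coth y+\coth y')/(\coth x+\coth x')$ maps to
$$f=\frac{cd'+c'd}{d+d'}=\bar c-\frac{(c-c')(d-d')}{2(d+d')}.$$
So $(e-\bar c)(f-\bar c)=(d-d')^2/4$, with $e=\infty$ and $f=\bar c$ when $c=c'$. This is the required harmonic conjugacy. ∎

## 3. Two copies

On two copies of a system let $G=\sum_{a,b}\Omega_{ab}R_a\otimes R_b$. The beam splitter $e^{i\theta G}$ preserves the total photon number. It acts on characteristic functions by rotating the pair of arguments $(x,y)$ through the angle $\theta$. Hence $\Phi\otimes\Phi$ intertwines the input and output beam splitters, for every Gaussian channel $\Phi$.

For positive trace-class $X,X'$ of finite energy, define the trace-class operator
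$$\mathcal G(X,X')=[G,X\otimes X']=\sum_{a,b}\Omega_{ab}\,(R_aX\otimes R_bX'-XR_a\otimes X'R_b).$$
Since $G(X\otimes X')^{1/2}$ is Hilbert–Schmidt, $i\mathcal G(X,X')$ is the trace-norm derivative of $e^{i\theta G}(X\otimes X')e^{-i\theta G}$ at $\theta=0$. Consequently
$$(\Phi\otimes\Phi)\,\mathcal G(X,X')=\mathcal G(\Phi X,\Phi X').\tag{6}$$

**Lemma 6.** *If $\rho,\rho'$ are finite-energy states and $\mathcal G(\rho,\rho')=0$, then $\rho=\rho'$ is a centered Gaussian state.*

*Proof.* The state $\rho\otimes\rho'$ is invariant under the beam splitters. So $\chi_\rho(x)=\chi_\rho(x\cos\theta)\chi_{\rho'}(x\sin\theta)$ for all $\theta$. The angles $\pi/2$ and $\pi$ show that $\chi_\rho=\chi_{\rho'}$ is even. The angle $\pi/4$ gives
$$\chi_\rho(x)=\chi_\rho(2^{-m/2}x)^{2^m}\longrightarrow e^{-x^TV(\rho)x/2}.\qquad∎$$

We will regularize with the Gaussian noise channel
$$\mathcal N_\varepsilon(Z)=\mathbb E\,W(x)ZW(x)^*,\qquad x\sim N(0,\varepsilon I).$$
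It maps every state to a faithful state, by irreducibility of the Weyl operators.

## 4. Proof of Theorem 1

It suffices to consider positive inputs [19]. Indeed, applying a completely positive map $\Psi$ to $\begin{pmatrix}|X^*|&X\\X^*&|X|\end{pmatrix}\ge0$ gives $\|\Psi(X)\|_q^2\le\|\Psi(|X^*|)\|_q\|\Psi(|X|)\|_q$.

Let $E=e^{-\varepsilon\hat N}$ on both the input and the output, and set
$$\Psi_\varepsilon(X)=E\,\mathcal N_\varepsilon\Phi(EXE)\,E.$$

**Proposition 7.** *Let $1<p<q<\infty$. The norm $\|\Psi_\varepsilon\|_{p\to q}$ is attained at a positive operator. All positive maximizers are multiples of Gaussian states with one and the same covariance matrix.*

*Proof.* Rescale $\Psi_\varepsilon$ to a map $\Psi$ of norm one. Put $\alpha=1/p$ and $\beta=1/q$, so that $\alpha>\beta$.

**Step 1: existence and regularity.** The map $X\mapsto EXE$ is compact from the Schatten class $S_p$ to $S_1$. The positive part of the unit ball of $S_p$ is weakly compact. So a positive maximizer exists.

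Let $X$ be any positive maximizer with $\|X\|_p=1$, and put
$$\sigma=\Psi(X),\qquad A=X^{p-1},\qquad Y=\sigma^{q-1}.$$
We have $\operatorname{Tr}\Psi^\dagger(Y)Z\le\|Z\|_p$ for all $Z\ge0$, with equality at $X$. The equality case of Hölder's inequality gives
$$\Psi^\dagger(Y)=A.\tag{7}$$

The noise makes $\sigma$ injective, and (7) then makes $X$ injective. Both $\sigma$ and $A$ are bounded by multiples of $E^2$. Since $t^r$ is operator monotone for $0<r\le1$, every positive power of $X$ or $\sigma$ is bounded by some $Ce^{-c\hat N}$ with $c>0$. In particular all these powers are trace class and have finite energy.

**Step 2: three admissible weights.** Write matrices in an eigenbasis of $X$, with eigenvalues $x_j$. On the entry $(j,k)$ put $z=\frac p2\log(x_j/x_k)$, $m=(x_jx_k)^{p/2-1}$, and
$$u=me^z=\frac{x_j^{p-1}}{x_k},\qquad v=me^{-z},\qquad H=m\varphi_\alpha(z)=\frac{x_j^{p-1}-x_k^{p-1}}{x_j-x_k}.$$
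Define the same quantities on the output using $\sigma,q,\beta$. Let
$$\Pi\delta=\delta-X\operatorname{Tr}(A\delta),\qquad T=\Psi\Pi.$$
By (7), $T=\Pi_\sigma\Psi$, where $\Pi_\sigma\eta=\eta-\sigma\operatorname{Tr}(Y\eta)$. The projection $\Pi$ is orthogonal for each of the three weights. We claim that $u,v,H$ are admissible for $T$.

Let $\delta$ be finitely supported. Then $\Pi\delta=OX$ with $O$ bounded. Applying $\Psi$ to $\begin{pmatrix}OXO^*&OX\\XO^*&X\end{pmatrix}\ge0$ gives
$$\sum_k|(T\delta)_{jk}|^2/\sigma_k\le\Psi(OXO^*)_{jj}.\tag{8}$$
Multiply by $\sigma_j^{q-1}$, sum over $j$, and use (7). This gives
$$u[T\delta]\le\operatorname{Tr}AOXO^*=u[\Pi\delta]\le u[\delta].$$
Taking adjoints gives the claim for $v$.

The weight $H$ is symmetric in $j,k$, so for $H$ it suffices to treat Hermitian $\delta$. Let $\zeta$ be a finitely supported Hermitian output matrix, and put $\zeta^0=\zeta-Y\operatorname{Tr}\sigma\zeta$. With $q^*$ the conjugate exponent,
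$$\operatorname{Tr}(Y+s\zeta^0)\Psi(X+s\Pi\delta)\le\|Y+s\zeta^0\|_{q^*}\|X+s\Pi\delta\|_p.$$
Each perturbation changes a finite block and rescales the rest, so we may expand in $s$. The left side equals $1+s^2\operatorname{Tr}\zeta T\delta$. The right side equals
$$1+\tfrac12s^2\big(H^{-1}[\zeta^0]+H[\Pi\delta]\big)+O(s^3).$$
The map $\zeta\mapsto\zeta^0$ is an orthogonal projection for $H^{-1}$. Hence $2\operatorname{Tr}\zeta T\delta-H^{-1}[\zeta]\le H[\delta]$. The supremum over $\zeta$ gives $H[T\delta]\le H[\delta]$.

**Step 3: a null direction.** Let $X'$ be a second normalized positive maximizer, possibly equal to $X$. Mark all its data with primes. On two copies define the weight $F$ by
$$F=mm'\varphi_\alpha(z+z')\ \text{ on the input},\qquad F=mm'\varphi_\beta(z+z')\ \text{ on the output}.$$
On the input, $F$ is the divided difference of $t^{p-1}$ at the eigenvalues of $X\otimes X'$. On the output it is that of $t^{q-1}$ at the eigenvalues of $\sigma\otimes\sigma'$.

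The operator $E\otimes E$ commutes with the beam splitters. Hence (6) holds for $\Psi$ and for $\Psi^\dagger$. Put
$$\xi=(\Pi\otimes\Pi')\,\mathcal G(X,X'),\qquad\eta=(T\otimes T')\xi=(\Pi_\sigma\otimes\Pi_{\sigma'})\,\mathcal G(\sigma,\sigma').$$
Then $\xi=[G^0,X\otimes X']$, where $G^0$ is obtained from $G$ by subtracting from the quadratures their means in the states $X^p$ and $X'^p$.

Entrywise, $F\xi=[G^0,A\otimes A']$. This differs from $\mathcal G(A,A')$ by terms of the form $A\otimes O$ and $O\otimes A'$, which pair to zero with $\xi$. The same holds on the output. Since $\xi$ and $\eta$ are anti-Hermitian, (7) gives
$$F[\xi]=-\operatorname{Tr}\xi\,\mathcal G(A,A')=-\operatorname{Tr}\eta\,\mathcal G(Y,Y')=F[\eta]<\infty.\tag{9}$$

**Step 4: $\xi$ and $\eta$ are supported where $z=z'$.** The weights
$$h=(u\otimes H',\ v\otimes H',\ H\otimes u',\ H\otimes v'),\qquad M=H\otimes H'$$
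are admissible for $T\otimes T'$. Define $P,Q$ as in (4), and fix $\theta\in(\beta,\alpha)$. By Lemma 4, $F_\theta=B_{L_\theta(h)}(P,Q)$ is admissible.

By Lemmas 4 and 5, $F_\theta\le F$ on the input and $F_\theta\ge F$ on the output. Both inequalities are strict where $z\ne z'$. Thus
$$F[\eta]\le F_\theta[\eta]\le F_\theta[\xi]\le F[\xi].$$
By (9) these are equalities, so $\xi$ and $\eta$ vanish where $z\ne z'$. As a commutator with $X\otimes X'$, the operator $\xi$ also vanishes where $z+z'=0$.

**Step 5: $\xi=0$.** Where $z=z'$ we have $F=w\otimes H'$, with $w=B_H(v,u)$ admissible for $T$. Therefore
$$F[\eta]=(w\otimes H')[\eta]\le(w\otimes H')[(T\otimes1)\xi]\le(w\otimes H')[\xi]=F[\xi].$$
Fix the second pair of indices of $\xi$, and call the resulting trace-class matrix $\delta$. By (9), $w[T\delta]=w[\delta]<\infty$.

Suppose $\delta\ne0$. By Step 4, $z$ has a constant value $z_0\ne0$ on the support of $\delta$. The minimizer in (1) for $w$ is $y=\tau x$, where
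$$\tau=\frac{u-v}{u+v+2H}.$$
By (5), $\tau=\tanh\alpha z$ on the input and $\tau=\tanh\beta z$ on the output. With $\tau_0=\tanh\alpha z_0$,
$$\begin{aligned}w[\delta]&=\tfrac12(1+\tau_0)^2v[\delta]+\tfrac12(1-\tau_0)^2u[\delta]+\tau_0^2H[\delta]\\&\ge\tfrac12(1+\tau_0)^2v[T\delta]+\tfrac12(1-\tau_0)^2u[T\delta]+\tau_0^2H[T\delta]\\&\ge w[T\delta].\end{aligned}$$

Both inequalities must be equalities. The first gives $u[T\delta]=u[\delta]$ and $v[T\delta]=v[\delta]$. The second gives $\beta z=\alpha z_0$ on the support of $T\delta$, by uniqueness of the minimizer in (1). Hence
$$e^{2z_0}=\frac{u[\delta]}{v[\delta]}=\frac{u[T\delta]}{v[T\delta]}=e^{2\alpha z_0/\beta}.$$
This contradicts $\alpha\ne\beta$.

So $[G^0,X\otimes X']=0$. Apply Lemma 6 to the corresponding displacements of $X/\operatorname{Tr}X$ and $X'/\operatorname{Tr}X'$. ∎

**Removing the regularization.** Fix $1\le p\le q\le\infty$. Choose $1<\tilde p<\tilde q<\infty$ whose reciprocals are within $1/s$ of those of $p,q$. Let $\gamma$ be a Gaussian maximizer for $\|\Psi_\varepsilon\|_{\tilde p\to\tilde q}$. The channel $\mathcal N_\varepsilon$ contracts all Schatten norms. Hölder's inequality therefore gives, for trace-class $X\ne0$,
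$$\frac{\|\Psi_\varepsilon X\|_{\tilde q}}{\|X\|_{\tilde p}}\le\frac{\|\Psi_\varepsilon\gamma\|_{\tilde q}}{\|\gamma\|_{\tilde p}}\le\|E^2\|_s\|E^2\|_s\,\frac{\|\Phi(E\gamma E)\|_q}{\|E\gamma E\|_p},\tag{10}$$
where the two factors refer to the input and the output. Both tend to $1$ as $s\to\infty$.

The operator $E\gamma E$ is a multiple of a Gaussian state, and displacements do not change the last ratio. So that ratio is at most the Gaussian supremum in Theorem 1. Let $s\to\infty$ and then $\varepsilon\to0$. Since $\Psi_\varepsilon X\to\Phi X$ in trace norm, the first assertion follows.

Now let $\Phi=\Phi_1\otimes\Phi_2$. The parity $R\mapsto-R$ on the second input maps maximizers to maximizers. By Proposition 7 the covariance matrix of $\gamma$ is block diagonal, so $E\gamma E$ is a product. The last ratio in (10) is then at most $\|\Phi_1\|_{p\to q}\|\Phi_2\|_{p\to q}$, and the same limits bound $\|\Phi\|_{p\to q}$ by this product. Product inputs give the reverse inequality. Theorem 1 is proved. ∎

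## 5. Proof of Theorem 2

We use the following standard facts [20]. Sets of states of bounded energy are compact in trace norm. The entropy is continuous on them, and it grows at most logarithmically with the energy. Gaussian channels map such sets into sets of bounded energy.

For a faithful finite-energy state $\rho$ with eigenvalues $x_j$, we now use on the entry $(j,k)$
$$z=\tfrac12\log\frac{x_j}{x_k},\qquad u=\frac1{x_k},\qquad v=\frac1{x_j},\qquad H=\frac{\log x_j-\log x_k}{x_j-x_k}.$$
Thus $(u,v,H)=m\,(e^z,e^{-z},\varphi_1(z))$ with $m=(x_jx_k)^{-1/2}$. For two such states, let $F=mm'\varphi_1(z+z')$ be the weight $H$ of $\rho\otimes\rho'$.

The Fisher information of $\rho$ is
$$\mathcal J(\rho)=\sum_{a,j,k}|(R_a)_{jk}|^2(x_j-x_k)\log(x_j/x_k)\in[0,\infty].$$

### 5.1 The first variation

Let $\rho,\rho'$ be faithful, centered and of finite energy. Put $V'=V(\rho')$, and define the Gaussian semigroup
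$$\chi_{\mathcal P_tZ}(x)=\chi_Z(e^{-t/2}x)\,e^{-(1-e^{-t})x^TV'x/2}.$$

**Lemma 8.** *The limit*
$$I(\rho|\rho')=\lim_{t\downarrow0}\frac{S(\mathcal P_t\rho)-S(\rho)}t$$
*exists in $(-\infty,\infty]$. It is finite exactly when $\mathcal J(\rho)$ is finite. If $\mathcal J(\rho)$ and $\mathcal J(\rho')$ are finite, then*
$$F[\mathcal G(\rho,\rho')]=2I(\rho|\rho')+2I(\rho'|\rho).\tag{11}$$

*Proof.* Use Williamson coordinates for $V'$ on both copies. This leaves $G$ unchanged. Let $\hat a$ range over the corresponding annihilation operators, and let $N=\operatorname{Tr}\rho'\hat a^*\hat a>0$, which depends on the mode. The generator of $\mathcal P_t$ is
$$\sum_{\hat a}(N+1)\mathcal D[\hat a]+N\mathcal D[\hat a^*],\qquad\mathcal D[b]Z=bZb^*-\tfrac12\{b^*b,Z\}.$$
We show that the limit equals
$$I(\rho)=\sum_{\hat a,j,k}|\hat a_{jk}|^2\big((N+1)x_k-Nx_j\big)\log(x_k/x_j).\tag{12}$$
The bounds
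$$-x_j\le x_k\log(x_k/x_j)\le(x_k-x_j)\log(x_k/x_j)+x_k\tag{13}$$
show that (12) is well defined, and finite exactly when $\mathcal J(\rho)$ is. Write $\rho_t=\mathcal P_t\rho$. These states are faithful, because $N>0$ in every mode.

*An integral identity.* For $0<\kappa<1$ put
$$S_\kappa(\rho)=\operatorname{Tr}\big[\kappa\log\kappa-(\rho+\kappa)\log(\rho+\kappa)\big].$$
Define $I_\kappa$ by replacing the logarithm in (12) with $\Delta_\kappa=\log\frac{x_k+\kappa}{x_j+\kappa}$. For initial states with a photon-number cutoff, direct differentiation gives
$$S_\kappa(\rho_t)-S_\kappa(\rho)=\int_0^tI_\kappa(\rho_s)\,ds.\tag{14}$$

The quantity $I_\kappa(\rho)$ is a finite sum of traces, each quadratic in $\hat a\rho^{1/2}$ or $\hat a^*\rho^{1/2}$ and linear in the bounded operator $\log(\rho+\kappa)$. If states converge in trace norm and their energies converge, then $(\hat N+1)^{1/2}\rho^{1/2}$ converges in Hilbert–Schmidt norm. So $I_\kappa$ converges, and it is bounded in terms of the energy. Removing the cutoff therefore proves (14) for all finite-energy states.

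As $\kappa\downarrow0$, we have $S_\kappa\uparrow S$, while $\Delta_\kappa$ keeps its sign and increases in modulus. The negative terms in $I_\kappa$ are dominated by $|\hat a_{jk}|^2x_j$. Monotone and dominated convergence give
$$S(\rho_t)-S(\rho)=\int_0^tI(\rho_s)\,ds.$$

*Continuity at $s=0$.* Put $\zeta(\rho)=(N+1)\hat a\rho-N\rho\hat a$ and
$$\tilde I(\rho)=\sum_{\hat a}\int_0^1\sum_{j,k}\frac{|\zeta(\rho)_{jk}|^2}{\theta(N+1)x_k+(1-\theta)Nx_j}\,d\theta.$$
Integrating in $\theta$ shows that
$$\tilde I(\rho)-I(\rho)=\sum_{\hat a}\log(1+1/N)\,(\operatorname{Tr}\rho\hat a^*\hat a-N),$$
which is continuous along the flow. The inner sum in $\tilde I$ equals
$$\sup_{O\text{ bounded}}\Big\{2\operatorname{Re}\operatorname{Tr}O^*\zeta(\rho)-\theta(N+1)\operatorname{Tr}\rho O^*O-(1-\theta)N\operatorname{Tr}\rho OO^*\Big\}.$$

On the function $\chi_\rho(x)e^{x^TV'x/2}$, the map $\zeta$ acts as a constant-coefficient first derivative and $\mathcal P_s$ acts by dilation. Hence $\zeta(\rho_s)=e^{-s/2}\mathcal P_s\zeta(\rho)$.

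The supremum formula and the Kadison–Schwarz inequality for $\mathcal P_s^\dagger$ now give $\tilde I(\rho_s)\le e^{-s}\tilde I(\rho)$. The same formula, strong continuity of $\mathcal P_s$ and Fatou's lemma give $\liminf_{s\downarrow0}\tilde I(\rho_s)\ge\tilde I(\rho)$. Thus $I(\rho_s)\to I(\rho)$, which proves that the limit is (12).

*Proof of (11).* Write $G_{jk,j'k'}$ for the matrix entries of $G$. By symmetry,
$$F[\mathcal G(\rho,\rho')]=2\sum|G_{jk,j'k'}|^2\,x_kx'_{k'}\Big(\log\frac{x_k}{x_j}+\log\frac{x'_{k'}}{x'_{j'}}\Big).$$
Both parts converge absolutely by (13). Since $G=-i\sum_{\hat a}(\hat a^*\otimes\hat a-\hat a\otimes\hat a^*)$ and $V'$ is in Williamson form,
$$\sum_{j',k'}|G_{jk,j'k'}|^2x'_{k'}=\sum_{\hat a}\big((N+1)|\hat a_{jk}|^2+N|\hat a_{kj}|^2\big).$$
The first logarithm therefore contributes $2I(\rho|\rho')$. Likewise the second contributes $2I(\rho'|\rho)$. ∎

### 5.2 The regularized problem

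Call the data *regular* if every $\Lambda_i$ is positive definite and every $\Phi_\ell$ is a Gaussian channel followed by $\mathcal N_\varepsilon$.

**Proposition 9.** *For regular data and $d_i>0$, the functional*
$$\mathcal F_d(\rho)=\mathcal C(\rho)-\sum_id_iS(\rho_i)$$
*has a unique minimizer among finite-energy tuples. It consists of centered Gaussian states.*

*Proof.* **Step 1: existence and faithfulness.** The energy is bounded along minimizing sequences. Compactness, continuity of entropy and lower semicontinuity of the quadratic terms give a minimizer $\rho$. Displacements change no entropies, so each $\rho_i$ is centered.

Each output $\sigma=\sigma_\ell=\Phi_\ell(\bigotimes\rho_i)$ is faithful. Data processing applied to the classical noise variable gives
$$D\big(W(y)\sigma W(y)^*\,\|\,\sigma\big)\le|y|^2/(2\varepsilon).\tag{15}$$
Adding (15) for $y$ and $-y$ gives
$$\sum_{j,k}|W(y)_{jk}|^2(\sigma_j-\sigma_k)\log(\sigma_j/\sigma_k)\le|y|^2/\varepsilon.$$
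Letting $y\to0$ along each axis, Fatou's lemma yields $\mathcal J(\sigma)<\infty$.

Suppose $\rho_i$ has a nontrivial kernel. Some displacement $\tau$ of $\rho_i$ gives this kernel probability $\omega>0$. Replace $\rho_i$ by $(1-t)\rho_i+t\tau$. The new outputs $\sigma_t$ satisfy $S(\sigma_t)\le-\operatorname{Tr}\sigma_t\log\sigma=S(\sigma)+O(t)$ by (15), so $\mathcal C$ rises by at most $O(t)$. Holevo's bound for the measurement of the kernel projection shows that $S(\rho_i)$ rises by at least $\omega t\log(1/t)-O(t)$. This contradicts minimality. So every $\rho_i$ is faithful.

**Step 2: one-copy inequalities.** For a matrix $\delta$ on $A_i$ put $\delta^0=\delta-\rho_i\operatorname{Tr}\delta$. Let $T_{\ell i}\delta$ be $\Phi_\ell$ applied to the product state with $\rho_i$ replaced by $\delta^0$. Let $\mu(\delta)=(\operatorname{Tr}R_a\delta)_a$. Fix $\lambda>0$ with $2\Lambda_i\ge\lambda$ for all $i$. For finitely supported matrices we claim
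$$u\Big[\sum_iT_{\ell i}\delta_i\Big]\le\sum_iu[\delta_i],\quad\text{and the same for }v,\tag{16}$$
$$\sum_\ell c_\ell H[T_{\ell i}\delta]+\lambda|\mu(\delta)|^2\le d_iH[\delta].\tag{17}$$

For (16), write $\delta_i^0=O_i\rho_i$ and put $O=\sum_iO_i$. The $O_i$ are bounded, have mean zero and act on independent systems. The argument for (8) bounds the left side by
$$\operatorname{Tr}O\big(\textstyle\bigotimes_i\rho_i\big)O^*=\sum_iu[\delta_i^0]\le\sum_iu[\delta_i].$$
Taking adjoints gives the claim for $v$.

For (17) we may assume that $\delta$ is Hermitian. Replace $\rho_i$ by $\rho_i\pm s\delta^0$ and displace back to zero mean. The displacement lowers $\mathcal C$ by $s^2\mu(\delta)^T\Lambda_i\mu(\delta)$. Add the two resulting minimality inequalities. With $\eta_\ell=T_{\ell i}\delta$ we obtain
$$\sum_\ell c_\ell\sum_\pm D(\sigma_\ell\pm s\eta_\ell\,\|\,\sigma_\ell)+\lambda s^2|\mu(\delta)|^2\le d_is^2H[\delta^0]+O(s^3).$$

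Let $\pi$ project onto finitely many eigenvectors of $\sigma_\ell$. Data processing under $Z\mapsto\pi Z\pi\oplus\operatorname{Tr}(1-\pi)Z$ bounds the sum over $\pm$ from below by $s^2H[\pi\eta_\ell\pi]+O(s^3)$. Divide by $s^2$, let $s\to0$, and then let $\pi\uparrow1$. Since $H[\delta^0]\le H[\delta]$, this proves (17).

**Step 3: comparing two minimizers.** Let $\rho'$ be any minimizer, possibly $\rho$ itself. Evolve each $\rho_i$ under the semigroup of §5.1 associated with $\rho_i'$. The characteristic functions show that $\sigma_\ell$ then evolves under the semigroup associated with $\sigma'_\ell$. Minimality and Lemma 8 give
$$\sum_id_iI(\rho_i|\rho_i')\le\sum_\ell c_\ell I(\sigma_\ell|\sigma'_\ell)+\sum_i\operatorname{tr}\Lambda_i\big(V(\rho_i')-V(\rho_i)\big)<\infty.$$
In particular all inputs have finite Fisher information.

Exchange $\rho$ and $\rho'$ and add. The quadratic terms cancel. With $\xi_i=\mathcal G(\rho_i,\rho_i')$ and $\eta_\ell=\mathcal G(\sigma_\ell,\sigma'_\ell)$, identity (11) gives
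$$\sum_id_iF[\xi_i]\le\sum_\ell c_\ell F[\eta_\ell]<\infty.\tag{18}$$

**Step 4: the reverse inequality, with a remainder.** Take the disjoint union of the two-copy index sets over $i$ on the input, and over $\ell$ on the output. In this step all two-copy weights are multiplied by $d_i$ on the $i$-th input and by $c_\ell$ on the $\ell$-th output. Define
$$(\mathbf T\omega)_\ell=\sum_i(T_{\ell i}\otimes T'_{\ell i})\,\omega_i.$$
Because the inputs are centered, (6) gives $\mathbf T\xi=\eta$.

Let $h=(u\otimes H',v\otimes H',H\otimes u',H\otimes v')$. Write $\omega_{i;jk}$ for the second-copy matrix obtained by fixing the first pair of indices of $\omega_i$. Apply (16) in the first copy and then (17) in the second. For finitely supported $\omega$ this gives
$$h_1[\mathbf T\omega]+\lambda\sum_{i,j,k}u_{jk}\,|\mu(\omega_{i;jk})|^2\le h_1[\omega].$$
The same holds for $h_2$ with $v$ in place of $u$. By symmetry $h_3$ and $h_4$ are admissible. Hence $L=L_1(h)$ is admissible.

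By Lemma 5, $F=B_L\big(B_0(h_2,h_3),B_0(h_1,h_4)\big)$. The minimizers in (1) give multipliers $f_0,\dots,f_4$ on the input such that
$$F[\omega]=L[f_0\omega]+\tfrac14\sum_{r=1}^4h_r[f_r\omega],\qquad F[\mathbf T\omega]\le L[\mathbf Tf_0\omega]+\tfrac14\sum_{r=1}^4h_r[\mathbf Tf_r\omega].$$
By (2) they satisfy $h_1f_1+h_2f_2=2F$. Combining these estimates,
$$F[\mathbf T\omega]+\frac\lambda4\sum_{i,j,k}\Big(u_{jk}\big|\mu\big((f_1\omega)_{i;jk}\big)\big|^2+v_{jk}\big|\mu\big((f_2\omega)_{i;jk}\big)\big|^2\Big)\le F[\omega].\tag{19}$$

We have $1/H'_{j'k'}\le(x'_{j'}+x'_{k'})/2$, and the energy is finite. So $\mu$ extends continuously to all arrays of finite $H'$-norm. Since $F[\xi]<\infty$, truncation and Fatou's lemma extend (19) to $\omega=\xi$.

By (18) the remainder in (19) vanishes. Using $h_1f_1+h_2f_2=2F$, we conclude that
$$\mu\big((F\xi/H')_{i;jk}\big)=0\qquad\text{for all }i,j,k.\tag{20}$$

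**Step 5: $\xi=0$.** Fix $i$ and drop the factor $d_i$. Let $r=((R_a)_{jk})_a$ and $r'=((R_a)_{j'k'})_a$, taken in the eigenbases of $\rho_i$ and $\rho_i'$. The entries of $F\xi_i$ are $-2(z+z')\,r^T\Omega r'$.

The matrix $C=\sum_{j,k}rr^*/H$ is finite, real and symmetric. The commutation relations give
$$\sum_{j,k}2z\,rr^*/H=\sum_{j,k}(x_j-x_k)\,rr^*=i\Omega.$$
Define $C'$ likewise. Then (20) reads $r^T\Omega(2zC'+i\Omega)=0$. Since $\Omega^2=-1$, this and its counterpart with the two minimizers exchanged become
$$2z\,r^T\Omega C'=i\,r^T,\qquad2z'\,C\Omega r'=-i\,r'.$$

Multiply the first equation on the left by $\bar r/H$ and sum over $j,k$. This gives $C'=C$. Now evaluate $4zz'\,r^T\Omega C\Omega r'$ using each of the two equations:
$$2iz'\,r^T\Omega r'=-2iz\,r^T\Omega r'.$$
So $F\xi_i=0$, that is, $\mathcal G(\rho_i,\rho_i')=0$. By Lemma 6, $\rho_i=\rho_i'$ is centered Gaussian. ∎

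### 5.3 Prescribing the entropies

Assume first that the data are regular. Let $\rho(d)$ be the minimizer of $\mathcal F_d$, and let $\mathsf m(d)$ be the minimum. Compactness and uniqueness make $d\mapsto S(\rho_i(d))$ continuous. Hence $\mathsf m$ is differentiable, with $\partial_i\mathsf m=-S(\rho_i(d))$.

Let $\tau$ be any finite-energy tuple with entropies $s_i$, and fix $0<\kappa<1$. Maximize $\mathsf m(d)+\sum d_is_i$ over $d_i\ge\kappa$. Testing with states of entropies $s_i+1$ bounds this function by $\text{const}-\sum d_i$, so the maximum is attained.

At a maximizing $d$, the Gaussian tuple $\rho=\rho(d)$ satisfies $S(\rho_i)\ge s_i$, with equality unless $d_i=\kappa$. From $\mathcal F_d(\rho)\le\mathcal F_d(\tau)$ we get
$$\mathcal C(\rho)\le\mathcal C(\tau)+\kappa\sum_iS(\rho_i)\le\mathcal C(\tau)+\kappa\big(\mathcal C(\rho)+C_0\big),$$
where $C_0$ depends only on the $\Lambda_i$. Thus $\mathcal C(\rho)\le(\mathcal C(\tau)+\kappa C_0)/(1-\kappa)$.

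In the Williamson form of $V(\rho_i)$, lower the symplectic eigenvalues towards $\frac12$ until the entropy equals $s_i$. This lowers the covariance matrix, so the old state is a mixture of displacements of the new one. By concavity of entropy, $\mathcal C$ does not increase. Letting $\kappa\to0$ proves (a) for regular data.

In the setting of (b), $\mathcal F_d$ is invariant under permutations of the $n$ copies and under parity on any one copy, applied simultaneously to all inputs. By uniqueness, each $V(\rho_i(d))$ is a direct sum of $n$ equal blocks. Lowering the symplectic eigenvalues equally in all blocks proves (b) for regular data.

For general data, replace $\Phi_\ell$ by $\mathcal N_\varepsilon\Phi_\ell$ and $\Lambda_i$ by $\Lambda_i+\varepsilon I$. This preserves the structure in (b). The resulting cost satisfies $\mathcal C_\varepsilon\ge\mathcal C$, and $\mathcal C_\varepsilon(\tau)\to\mathcal C(\tau)$ as $\varepsilon\to0$. The Gaussian infimum of $\mathcal C$ is therefore at most $\mathcal C(\tau)$. Theorem 2 is proved. ∎
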